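# Graded Calabi–Yau $A_\infty$-categories determined by their Hochschild cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study saturated $\mathbb Z/2$-graded Calabi–Yau $A_\infty$-categories that carry a rational grading. We prove that if the Hochschild cohomology of such a category is the graded Jacobian ring of a quasi-homogeneous isolated singularity, then the category is the category of matrix factorizations of that singularity, up to stabilization. No assumption is made on its objects or on its deformations. We also show that the categories with even Hochschild cohomology and dimension less than one have an ADE classification. Both results rest on a rigidity theorem, proved by reduction modulo $p$: along a non-trivial deformation of positive weight, the Euler field cannot stay nilpotent.

## 1. Introduction

### 1.1. A converse to Kontsevich's proposal

Kontsevich [Kon] proposed that the Gromov–Witten invariants of a symplectic manifold should be extracted from its Fukaya category. Amorim and Tu [AT] carried this out for saturated Calabi–Yau $A_\infty$-categories with semi-simple Hochschild cohomology. They classified the primitive forms of such a category, and deduced that in this case homological mirror symmetry implies enumerative mirror symmetry.

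This paper goes in the opposite direction, and asks when closed-string data determine the category. In general they do not: all K3 surfaces have the same Hochschild cohomology ring. In physics, the question of when a chiral ring forces a Landau–Ginzburg description goes back to [VW, LVW]. The ADE classification of the theories of small central charge was derived in [CV] from unitarity and the integrality of soliton numbers. Neither input is available for an abstract category. We prove categorical forms of both statements.

### 1.2. The graded case

We work over $\mathbb C$. A *grading* of a $\mathbb Z/2$-graded $A_\infty$-algebra is a decomposition into rational *weights*, independent of the parity, for which $\mathfrak m_k$ has weight $(2-k)/2$. A $\mathbb Z$-graded algebra is an example, with weight equal to half the degree. Matrix factorizations of a quasi-homogeneous polynomial of weight one give another. Hochschild cohomology inherits a grading. We consider the following condition.

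> $(\dagger)$ $\mathcal C={\sf Perf}(A)$, where $A$ is graded, smooth, proper and Calabi–Yau, and the ring $J=HH^\bullet(A)$ is even and local.

Locality only says that $\mathcal C$ is indecomposable.

**Theorem 1.1.** *Let $\mathcal C$ be as in $(\dagger)$. Assume that, as a graded ring,*
$$J\cong\mathbb C[x_1,\dots,x_n]/(f_1,\dots,f_n),$$
*where $x_i$ has weight $q_i\in(0,1)$ and $f_i\in(x)^2$ has weight $1-q_i$. Then there is a quasi-homogeneous polynomial $W(x)$ of weight one, with an isolated critical point, such that*
$$\mathcal C\simeq{\sf MF}(W)\qquad\text{or}\qquad\mathcal C\simeq{\sf MF}(W+z^2).$$
*If $J$ is the Jacobian ring of a quasi-homogeneous $W_0\in(x)^3$ of weight one, we may take $W=W_0$.*

The two cases are distinguished by the parity of the Calabi–Yau structure. The theorem shows in particular that a complete intersection with these weights can only occur if it is a Jacobian ring.

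The ring $J$ is a Frobenius algebra [AT, Theorem 2.4]. We call the weight $\hat c$ of its socle the *dimension* of $\mathcal C$. For a $\mathbb Z$-graded category it is the usual Calabi–Yau dimension.

**Theorem 1.2.** *A category as in $(\dagger)$ has $\hat c<1$ if and only if it is equivalent, as a graded category is to its underlying $\mathbb Z/2$-graded one, to ${\sf MF}(W)$ with $W$ a simple singularity of type $A$, $D$ or $E$.*

Here and in Theorem 1.1, equivalence means Morita equivalence of the underlying $\mathbb Z/2$-graded categories.

The difficulty in both theorems is that the ring $J$ says nothing a priori about the deformations of $\mathcal C$. Every Frobenius algebra underlies a constant Frobenius manifold, and we must show that such degenerate structures do not come from categories. Call a class in $J$ *relevant* if its weight is less than one. The relevant deformations are parametrized by an affine space $M$. Over $M$ we have the family $\mathcal J$ of Hochschild cohomology rings and the Euler field ${\sf Eu}\in\mathcal J$ (see Section 2.2).

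**Theorem 1.3.** *Let $\mathcal C$ be as in $(\dagger)$. The origin is the only point of $M$ at which ${\sf Eu}$ is nilpotent. Consequently, every relevant deformation other than a scalar curvature splits the Hochschild cohomology into a non-trivial product of rings.*

For matrix factorizations this is Varchenko's theorem that lower deformations are never $\mu$-constant [Var1], which he proved by Hodge theory. We borrow from [Var2] the idea of homogenizing a deformation with extra variables. This produces a smooth and proper family over the affine line. In place of Hodge theory we apply to it the Fontaine–Laffaille structure of Petrov–Vaintrob–Vologodsky [PVV].

Earlier results that identify a category with ${\sf MF}(W)$ start from a generator whose endomorphisms form a deformed exterior algebra; see [Dyc, Smi]. The Mather–Yau theorems of [HK, Kalck] compare two categories already known to be matrix factorization categories. Kikuta–Ouchi–Takahashi [KOT] obtain a Dynkin classification from a stability condition of global dimension less than one. Our hypotheses involve no objects and no stability condition. We do not know whether the grading can be dispensed with, or whether Theorem 1.1 holds for complete intersections with arbitrary weights.

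### 1.3. Applications to Fukaya categories and mirror symmetry

Let $\mathcal F$ be a saturated summand of the Fukaya category of a closed monotone symplectic manifold. Let $Q$ be the corresponding summand of small quantum cohomology. Theorem 1.1 has the following immediate consequence.

**Corollary 1.4.** *Assume that $\mathcal F$ is graded and that the closed-open map $Q\to HH^\bullet(\mathcal F)$ is an isomorphism. If $Q$, with the induced weights, is the Jacobian ring of a quasi-homogeneous $W\in(x)^3$ of weight one, then $\mathcal F$ is Morita equivalent to ${\sf MF}(W)$ or ${\sf MF}(W+z^2)$.*

In this situation mirror symmetry for the small quantum cohomology ring implies homological mirror symmetry. The closed-open map is assumed to be an isomorphism in [AT] as well; see [AFOOO] for a criterion. Kim [Kim] constructs gradings when $c_1$ acts on $Q$ as a scalar and the generators admit graded lifts, and computes the weights from the quantum product.

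### 1.4. Organization of the paper

Section 2 collects facts about deformations. Section 3 develops a Legendre transform that converts a relation among Kodaira–Spencer classes into a Morita equivalence. Theorems 1.3, 1.1 and 1.2 are proved in Sections 4, 5 and 6 respectively.

### 1.5. Conventions and notations

All algebras are strictly unital and $\mathbb Z/2$-graded. A proper algebra is *Calabi–Yau* if its diagonal bimodule is isomorphic to a shift of its linear dual. Equivalently, some functional on $HH_\bullet(A)$ induces a perfect pairing on $H(A)$. In that case $HH_\bullet(A)^\vee$ is free of rank one over $HH^\bullet(A)$, so the cap product action is faithful. We write ${\sf Cl}_1$ for the Clifford algebra on one odd generator.

## 2. Hochschild invariants of deformations

### 2.1. Curved deformations

Let $CC^\bullet(A)$ be the normalized Hochschild cochain complex. A deformation $\mathfrak A$ of $A$ over $T=\mathbb C[[t_1,\dots,t_n]]$ is a curved $T$-linear $A_\infty$-structure $\mathfrak m(t)$ on $A[[t]]$ with $\mathfrak m(0)=\mathfrak m$. The ring $HH^\bullet(\mathfrak A/T)$ is the cohomology of $CC^\bullet(A)[[t]]$ for the differential $[\mathfrak m(t),-]$. With the sign used in [AT], we put
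$$\kappa_i=-[\partial\mathfrak m/\partial t_i]\in HH^\bullet(\mathfrak A/T).$$
These data are invariant under quasi-isomorphism and gauge equivalence.

If $A$ is a semi-free dg algebra, the inclusion of dg Lie algebras $A[1]\oplus{\sf Der}(A)\subset CC^\bullet(A)[1]$ is a quasi-isomorphism. So every deformation is equivalent to a curved dg algebra $(A[[t]],d,h)$, with undeformed product, $d^2=[h,-]$ and $dh=0$. We use such models freely. Twisting by an odd element $\delta$ replaces $(d,h)$ by $(d+[\delta,-],\ h+d\delta+\delta^2)$.

If $HH^\bullet(A)$ is even and finite-dimensional, deformations are unobstructed. By homological perturbation, $HH^\bullet(\mathfrak A/T)$ is then free over $T$ and commutes with base change.

### 2.2. Relevant deformations

Let $A$ be as in $(\dagger)$. Choose a homogeneous basis $\varphi_0=1,\varphi_1,\dots$ of $J$, with weights $q_a$. Set
$$R=\mathbb C[t_a:q_a<1],\qquad{\rm wt}(t_a)=1-q_a,\qquad M={\rm Spec}\,R.$$
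Solving the Maurer–Cartan equation homogeneously gives a deformation over the completion of $R$ with $\kappa_a|_{t=0}=\varphi_a$. We arrange that $t_0$ enters only as the scalar curvature $-t_0$.

Homogeneous power series in the $t_a$ are polynomials. So the Hochschild cohomology of this deformation is the completion of a graded $R$-algebra $\mathcal J$. It has a homogeneous basis lifting the $\varphi_a$, whose members of weight less than one are the $\kappa_a$. The Euler field is
$${\sf Eu}=\sum_a(1-q_a)\,t_a\kappa_a.$$

### 2.3. The spectral cover

Equip $T[p_1,\dots,p_n]$ with the Poisson bracket $\{p_i,t_j\}=\delta_{ij}$. An ideal is *involutive* if it is closed under the bracket.

**Lemma 2.1.** *Let $A$ be proper and Calabi–Yau, with $HH^\bullet(A)$ even and finite-dimensional. For a deformation $\mathfrak A$, let $I$ be the kernel of the map $T[p]\to HH^\bullet(\mathfrak A/T)$, $p_i\mapsto\kappa_i$. Then $I$ and $\sqrt I$ are involutive, and every irreducible component of $V(I)$ is Lagrangian.*

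*Proof.* Hochschild homology is concentrated in one parity, so the negative cyclic homology $N$ of $\mathfrak A$ is free over $T[[u]]$. Getzler's flat connection [Get; AT, §4.1] gives commuting operators $P_i=u\nabla_i$ on $N$ with $[P_i,t_j]=u\delta_{ij}$. On $N/uN=HH_\bullet(\mathfrak A/T)$ the operator $P_i$ is $\kappa_i\cap-$. By the Calabi–Yau property and Nakayama's lemma, the annihilator of $N/uN$ is $I$.

Lift $f,g\in I$ to polynomials in the $P_i$. These act on $N$ as $uF$ and $uG$ for some operators $F$ and $G$. Their commutator is $u^2[F,G]$, and it is also $u$ times a lift of $\{f,g\}$. Hence $\{f,g\}\in I$.

The involutivity of $\sqrt I$ is Gabber's theorem [Gab], applied to $N/u^2N$. Finally $T[p]/I$ embeds in a finite free $T$-module, so all components have dimension $n$. $\square$

For homogeneous deformations with parameters of positive weight, the same statements hold over the polynomial ring.

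### 2.4. Matrix factorizations

Let $W\in(x)^2$ have an isolated critical point at the origin. Let $A_W$ be the endomorphism algebra of the Koszul matrix factorization of $W$ over $\mathbb C[[x]]$. By [Dyc], $A_W$ is smooth, proper and Calabi–Yau, and ${\sf Perf}(A_W)={\sf MF}(W)$. Its Hochschild cohomology is the Jacobian ring ${\sf Jac}(W)$, represented by the central elements $f(x)$. Its Hochschild homology is free of rank one over this ring. Also $A_{W+z^2}\simeq A_W\otimes{\sf Cl}_1$.

## 3. The Legendre transform

The construction of this section is an algebraic form of the Legendre transform of Kapustin–Rozansky [KR]; see also [Tel, §3].

### 3.1. Koszul modules

A *twisted module* over a curved dg algebra $(\mathfrak B,d,h)$ is a pair $(V\otimes\mathfrak B,\delta)$. Here $V$ is finite-dimensional, and $\delta\in{\rm End}(V)\otimes\mathfrak B$ is odd with $h+d\delta+\delta^2=0$. Twisted modules form a dg category.

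Suppose that $\mathfrak B=B[[z_1,\dots,z_r]]$, with $\mathbb C[[z]]$-linear operations and $h\in(z)$. Then $B=\mathfrak B/(z)$ is a dg algebra. Let $\Lambda$ be the exterior algebra on $\theta_1,\dots,\theta_r$, and put $\iota_i=\partial/\partial\theta_i$. A *Koszul module* is a twisted module
$$Q=\Big(\Lambda\otimes\mathfrak B,\ \sum z_i\iota_i+\delta'\Big)$$
such that $\delta'$ does not lower the exterior degree and the projection $\varepsilon:Q\to\Lambda^0\otimes B=B$ is closed.

**Lemma 3.1.**

1. *There is a Koszul module in which $\delta'$ is multiplication by an element $\gamma\in\Lambda^{\ge1}\otimes\mathfrak B$.*
2. *For any Koszul module $Q$ and any twisted module $P$, the map ${\rm Hom}(P,Q)\to{\rm Hom}(P,B)$ is a quasi-isomorphism.*
3. *Any two Koszul modules are homotopy equivalent.*

*Proof.* Let $\partial=\sum z_i\iota_i$. It is exact on $\ker\varepsilon$.

For (1), we must solve $\rho:=h+(\partial+d)\gamma+\gamma^2=0$. Start from $\gamma=0$, and suppose that the lowest component of $\rho$ has exterior degree $j$. This component lies in $(z)$ if $j=0$. For $j>0$ it is $\partial$-closed, by the identity $(\partial+d)\rho+[\gamma,\rho]=0$. It can therefore be removed by changing $\gamma$ in degree $j+1$. The process ends after finitely many steps.

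For (2), the map is surjective. The lowest component of a cocycle in its kernel is $\partial$-exact, so it can be removed by subtracting a coboundary. Again the process ends. Part (3) follows from (2) by the Yoneda lemma. $\square$

Suppose now that $\mathfrak B$ is obtained from a deformation $\mathfrak A$ by base change to a power series ring $O$ containing the $z_i$, followed by adding an element of $O$ to the curvature. A scalar curvature does not change the normalized cochain complex. So there is a ring map $HH^\bullet(\mathfrak A/T)\to HH^\bullet(\mathfrak B/O)$.

**Lemma 3.2.** *Let $Q$ be as in Lemma 3.1(1), and let $D={\rm End}(Q)$. There is an $O$-algebra map*
$$\Phi:HH^\bullet(\mathfrak B/O)\to HH^\bullet(D/O)$$
*with $\Phi[\partial_v\mathfrak m_{\mathfrak B}]=[\partial_v\mathfrak m_D]$ for every coordinate $v$ on $O$. The class $[\partial_v\mathfrak m_D]$ vanishes in $HH^\bullet(D/O')$ for any subring $O'\subset O$ killed by $\partial_v$.*

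*Proof.* Extend a cochain to ${\rm End}(\Lambda)\otimes\mathfrak B$ by multiplying the matrix factors. Then insert $\delta$ between its arguments in all possible ways. The sum is finite in each arity, because normalized cochains vanish on $z_i\iota_i$ and more than $r$ consecutive insertions of $\gamma$ give zero. This is the usual twisting map, and it respects differentials and cup products.

Differentiating the formula for $\mathfrak m_D$ shows that $\partial_v\mathfrak m_D$ and $\Phi(\partial_v\mathfrak m_{\mathfrak B})$ differ by the coboundary of the $0$-cochain $\pm\partial_v\delta$. Over $O'$, the operator $\partial_v$ is a $1$-cochain with coboundary $-\partial_v\mathfrak m_D$. $\square$

### 3.2. Splitting off a potential

**Proposition 3.3.** *Let $\mathfrak A$ be a deformation of $A$ over $T=\mathbb C[[t_1,\dots,t_n]]$. Let $W\in(x)^2$ be a polynomial whose only critical point is the origin. Suppose that*
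$$t_i+\partial_iW(\kappa_1,\dots,\kappa_n)=0\quad\text{in }HH^\bullet(\mathfrak A/T),\qquad i=1,\dots,n.$$
*Then $A$ is Morita equivalent to $A_W\otimes A'$ for some dg algebra $A'$.*

*Proof.* Let $S=\mathbb C[[x_1,\dots,x_n]]$. Let $\mathfrak B$ be $\mathfrak A[[x]]$ with curvature $h+\sum x_it_i$. Choose $\gamma$ for $\mathfrak A$ as in Lemma 3.1(1), with $z=t$. Then
$$\delta=\sum t_i\iota_i+\gamma-\sum x_i\theta_i$$
defines a Koszul module $Q$ over $\mathfrak B$. Put $D={\rm End}(Q)$ and $A'=D/(x)$. Thus $D$ is an uncurved deformation of $A'$ over $S$.

**Step 1. $D$ is quasi-isomorphic to $A$.** Consider the $(A,D)$-bimodule
$$N={\rm Hom}(Q,A[[x]])=A[[x]]\otimes\Lambda^\vee.$$
By Lemma 3.1, the map $D\to N$, $f\mapsto\varepsilon f$, is a quasi-isomorphism.

Filter the subcomplex $N_0=A[x]\otimes\Lambda^\vee$ by the sum of the polynomial and exterior degrees. The associated graded complex is $A$ tensored with the Koszul complex of $x$. Hence $A\to N_0$, $a\mapsto a\varepsilon$, is a quasi-isomorphism.

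The coefficient of $\theta_i$ in $\gamma$ reduces at $t=0$ to $-\partial_ih(0)$. So $x_i$ acts on $H(N_0)=H(A)$, up to sign, by the image of $\kappa_i|_{t=0}$. This class is nilpotent, because $\partial_jW(\kappa)|_{t=0}=0$ for all $j$. Therefore $N_0$ is quasi-isomorphic to its $x$-adic completion $N$.

The cycle $\varepsilon$ thus generates $N$ freely on both sides, up to quasi-isomorphism. It follows that $A\simeq D$, and that each $x_i$ is nilpotent in $H(D)$.

**Step 2. The Kodaira–Spencer classes of $D$.** Apply Lemma 3.2 with $v=t_i$ and $O'=S$. It gives $\Phi(\kappa_i)=x_i$ in $HH^\bullet(D/S)$. Taking $v=x_i$ instead, we obtain
$$[\partial_{x_i}\mathfrak m_D]=t_i=-\Phi\big(\partial_iW(\kappa)\big)=-\partial_iW(x).$$
So the curved deformation $\mathfrak m_D+W(x)$ of $A'$ has vanishing Kodaira–Spencer classes.

**Step 3. This deformation is trivial.** Suppose that after a gauge transformation it has the form $\mathfrak m_{A'}+\nu+O(x^{k+1})$, with $\nu$ of degree $k\geq1$ in $x$. The vanishing of the Kodaira–Spencer classes modulo $(x)^k$ says that each $\partial_i\nu$ is exact. So $\nu=\frac1k\sum x_i\partial_i\nu$ is exact, and a gauge transformation of order $k$ removes it.

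In the limit we obtain a strictly unital curved $A_\infty$-isomorphism to the constant deformation $A'[[x]]$. Its length-zero component is an odd element $b\in(x)A'[[x]]$ with $db+b^2=W$. Its other components give an $S$-linear $A_\infty$-isomorphism
$$D\cong(A'[[x]],\,d+[b,-])={\rm End}(P).$$
Here $P=(A'[[x]],b)$ is a twisted module over the curved algebra $(A'[[x]],d,-W)$.

**Step 4.** Each $x_i$ is nilpotent in $H\,{\rm End}(P)$. So $P$ generates the same thick subcategory as its tensor product with the Koszul complex of $x$. That tensor product is a Koszul module. Another Koszul module is obtained by tensoring $A'$ with the Koszul matrix factorization of $W$. The two are homotopy equivalent by Lemma 3.1(3). By Lemma 3.1(2), the endomorphism algebra of the second is quasi-isomorphic to $A_W\otimes A'$. $\square$

### 3.3. The semi-simple case

The next lemma is in the spirit of Schommer-Pries' theorem that tori detect invertibility [SP]. It shows that the categories considered in [AT, §3] are products of categories of Clifford modules.

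**Lemma 3.4.** *A smooth, proper, Calabi–Yau algebra $A$ with $HH^\bullet(A)=\mathbb C$ is Morita equivalent to $\mathbb C$ or to ${\sf Cl}_1$.*

*Proof.* The diagonal $\Delta$ is an exceptional object of the Calabi–Yau category ${\sf Perf}(A^e)$. Its left and right orthogonals coincide, so it generates a direct factor of this category. Since $HH^\bullet(A^e)=\mathbb C$ has no non-trivial idempotents, $\Delta$ generates.

The free module $A^e$ is therefore a sum of shifts of $\Delta$, and $H(A)\otimes H(A)^{op}$ is a matrix superalgebra. So $H(A)$ is simple, that is, a matrix superalgebra over $\mathbb C$ or ${\sf Cl}_1$. Such an algebra is separable, hence $A$ is formal. $\square$

**Corollary 3.5.** *In Proposition 3.3, assume that $A$ is smooth, proper and Calabi–Yau, with $\dim HH^\bullet(A)=\dim{\sf Jac}(W)$. Then ${\sf Perf}(A)$ is equivalent to ${\sf MF}(W)$ or ${\sf MF}(W+z^2)$.*

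*Proof.* The algebra $A'$ is proper, and the Künneth formula gives $HH^\bullet(A')=\mathbb C$. Restrict the diagonal of $A_W\otimes A'$ to $A'$-bimodules. It becomes a finite sum of shifts of $A'$, and it stays perfect because $A_W$ is proper. So $A'$ is smooth.

Restricting the Calabi–Yau isomorphism in the same way shows that $A'^\vee$ is a summand of a sum of shifts of $A'$. By a dimension count it is a single shift. Now apply Lemma 3.4. $\square$

## 4. Rigidity of relevant deformations

### 4.1. Families over the affine line

We use the following theorem of Petrov, Vaintrob and Vologodsky.

**Theorem 4.1** ([PVV]). *Let $D$ be a smooth and proper $\mathbb Z$-graded dg algebra over a smooth affine curve over a field $k$.*

1. *If $k=\mathbb C$, the Gauss–Manin connection on $HP_\bullet(D)$ has regular singularities.*
2. *Let $k$ be perfect of odd characteristic $p$. Assume that the curve and $D$ lift to $W_2(k)$, and that Hochschild homology and cohomology vanish in degrees $m$ with $|m|\ge p-2$. Then $HP_\bullet(D)$ is the inverse Cartier transform of its associated graded Higgs module. The latter is Hochschild homology, with Higgs field the cap product with the Kodaira–Spencer class.*

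The $p$-curvature of an inverse Cartier transform is, up to sign, the Frobenius pull-back of the Higgs field [OV, Theorem 2.8].

**Proposition 4.2.** *Let $D$ be a graded, smooth and proper dg algebra over $\mathbb C[\lambda]$, where $\lambda$ has weight zero and the weights of $D$ have bounded denominators. Then $HH_\bullet(D/\mathbb C[\lambda])$ is free, and the Kodaira–Spencer class acts on it by zero.*

*Proof.* Suppose first that $D$ is $\mathbb Z$-graded. Periodic cyclic homology carries a connection, so it is a vector bundle. Kaledin's degeneration theorem [Kal], applied to the fibers, shows that their Hochschild homology has constant dimension. Hence $HH_\bullet$ is free.

A connection on $\mathbb A^1$ with a regular singularity at infinity is trivial. So Theorem 4.1(1) gives a flat basis of $HP_\bullet$ over $\mathbb C[\lambda]$.

By [Toë], $D$ descends to a smooth and proper algebra over $\Omega[\lambda]$, for a finitely generated subring $\Omega\subset\mathbb C$. Enlarging $\Omega$, we may assume the following:

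- $\Omega$ is smooth over $\mathbb Z$;
- the homology groups and the graded pieces of the Hodge filtration are free;
- the flat basis is defined over $\Omega[\lambda]$.

At every closed point of ${\rm Spec}\,\Omega$ of large characteristic, Theorem 4.1(2) applies and the $p$-curvature is zero. So the Higgs field vanishes at all these points. They are dense, and therefore it vanishes.

In general, choose $\ell\ge3$ such that $w-\epsilon/2\in\frac1\ell\mathbb Z$ for every element of weight $w$ and parity $\epsilon$. The residue of $w-\epsilon/2$ modulo $\mathbb Z$ is preserved by the operations, so it defines an action of $G=\mu_\ell$. Put $D'=D\otimes A_{z_1^\ell+z_2^\ell}$.

The crossed product $D'\rtimes G$ is smooth and proper. It has idempotents $e_a$ indexed by the characters $a\in\{0,\frac1\ell,\dots,\frac{\ell-1}\ell\}$. Giving an element of $e_aD'e_b$ of weight $w$ the degree $2(w-a+b)$ makes it $\mathbb Z$-graded. Its Hochschild homology contains $HH_\bullet(D')^G$ as a direct summand, compatibly with the Kodaira–Spencer class.

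Every character of $G$ occurs in $HH_\bullet(A_{z_1^\ell+z_2^\ell})$. So every isotypic component of $HH_\bullet(D)$ is a summand of $HH_\bullet(D')^G$, and the first case applies. $\square$

### 4.2. Nilpotent deformations

The next theorem needs neither the Calabi–Yau property nor evenness.

**Theorem 4.3.** *Let $A$ be graded, smooth and proper. Let*
$$\mathfrak m(s)=\mathfrak m+s^j\nu+O(s^{j+1}),\qquad j\ge1,$$
*be a homogeneous deformation $\mathfrak A$ of $A$, where $s$ has positive rational weight. If $\kappa=-[\partial_s\mathfrak m]$ is nilpotent in $HH^\bullet(\mathfrak A/\mathbb C[[s]])$, then $[\nu]$ acts by zero on $HH_\bullet(A)$.*

*Proof.* Use a graded curved dg model, with curvature $h(s)=sh_1(s)$. Write ${\rm wt}(s)=r/k$ with integers $r\geq1$ and $k\ge j+2$. Introduce variables $y_1,\dots,y_r$ of weight $1/k$ and a variable $\lambda$ of weight zero. Put $Y=y_1\cdots y_r$ and $B=A[\lambda]$.

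Let $\mathfrak B=B[[y]]$ be the base change of $\mathfrak A$ along $s=\lambda Y$, with curvature $h(\lambda Y)-\sum y_i^k$. The element
$$\delta=\sum y_i\iota_i+\sum y_i^{k-1}\theta_i-\lambda\frac{Y}{y_1}\,h_1(\lambda Y)\,\theta_1$$
defines a Koszul module $Q$. Let $D={\rm End}(Q)$. It is flat over $\mathbb C[\lambda]$, and $D/\lambda D\simeq A\otimes A_{\sum y_i^k}$.

**Step 1. $D$ is proper and has a graded model.** By Lemma 3.1, $D\simeq\Lambda^\vee\otimes B$ as a complex, so $D$ is proper. Give $\theta_i$ the weight $1/k-1/2$, so that $\delta$ is homogeneous. The same lemma, applied in each weight, shows that the span of the homogeneous elements of $D$ is a quasi-isomorphic graded subalgebra.

**Step 2. Each $y_i$ is nilpotent in $HH^\bullet(D/\mathbb C[\lambda])$.** Lemma 3.2, with $v=y_i$, gives
$$k\,y_i^{k-1}=-\lambda\frac Y{y_i}\,\Phi\big(\kappa(\lambda Y)\big).$$
The right side is nilpotent by assumption.

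**Step 3. $D$ is smooth over $\mathbb C[\lambda]$.** Let $\bar Q=Q/(y)$ and $\bar Q^\vee={\rm Hom}_B(\bar Q,B)$. By Lemma 3.1, $\bar Q^\vee\simeq D$ as a right $D$-module. The dual of $Q$ becomes a Koszul module after reversing the exterior degree. So likewise $\bar Q\simeq D$ as a left $D$-module, up to shift.

The exact functor $N\mapsto\bar Q\otimes_BN\otimes_B\bar Q^\vee$ therefore sends the free $B$-bimodule to a shift of the free $D$-bimodule. It sends the diagonal $B$, which is perfect, to ${\rm End}_B(\bar Q)=D/(y)$. So $D/(y)$ is a perfect $D$-bimodule.

Now $D/(y)$ is quasi-isomorphic to the Koszul complex of $y_1,\dots,y_r$ on the diagonal bimodule $D$. By Step 2, $D$ lies in the thick subcategory generated by this complex. Hence $D$ is smooth.

**Step 4.** Write $\partial_s\mathfrak m=s^{j-1}\tilde\nu(s)$. Then $\tilde\nu$ is a cocycle and $\tilde\nu(0)=j\nu$. By Lemma 3.2, the Kodaira–Spencer class of $D$ over $\mathbb C[\lambda]$ is
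$$\lambda^{j-1}\,Y^j\,\Phi\big(\tilde\nu(\lambda Y)\big).$$
By Proposition 4.2 it acts by zero on the free module $HH_\bullet(D/\mathbb C[\lambda])$. Divide by $\lambda^{j-1}$ and set $\lambda=0$. We find that $[\nu]\otimes Y^j$ acts by zero on
$$HH_\bullet(A)\otimes HH_\bullet\big(A_{\sum y_i^k}\big).$$
Since $j\le k-2$, the class $Y^j$ is non-zero in ${\sf Jac}(\sum y_i^k)$. So it acts non-trivially on the second factor, and $[\nu]$ acts by zero on the first. $\square$

**Corollary 4.4.** *Let $A$ be as in $(\dagger)$.*

1. *A homogeneous nilpotent element of $\mathcal J$ of weight less than one has zero image in $J$.*
2. *The maximal ideal of $J$ is concentrated in positive weights.*

*Proof.* (1) Let $v$ be such an element, of weight $q$. For weight reasons $v=\sum v_a\kappa_a$ with $v_a\in R$ and all $q_a<1$. Let $t(s)$ be the integral curve of $\sum v_a\partial_a$ through the origin. It is homogeneous when $s$ has weight $1-q>0$.

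The deformation pulled back to this curve has Kodaira–Spencer class $v(t(s))$, which is nilpotent. Its first-order term is $-v|_{t=0}$. By Theorem 4.3 and the faithfulness of the cap product, $v|_{t=0}=0$.

(2) Lift a nilpotent class of weight at most zero to a homogeneous element of $\mathcal J$. The coefficients of its characteristic polynomial have weight at most zero, so they are constant. The lift is therefore nilpotent, and (1) applies. $\square$

*Proof of Theorem 1.3.* Suppose that ${\sf Eu}$ is nilpotent at a point $c\ne0$. Choose $k$ such that all $k_a=k(1-q_a)$ are integers. Pull the deformation back to the curve $t_a=c_as^{k_a}$, where $s$ has weight $1/k$.

The Kodaira–Spencer class along this curve is $k\,{\sf Eu}/s$, which is nilpotent by homogeneity. The leading term of the deformation represents $-\sum c_a\varphi_a$, the sum being over those $a$ with $c_a\ne0$ and $k_a$ minimal. This class is non-zero, which contradicts Theorem 4.3.

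For the last statement, suppose that the fiber of $\mathcal J$ at $c$ is local. Changing $c_0$ shifts ${\sf Eu}$ by a scalar, so we can make it nilpotent. Hence $c$ lies on the $t_0$-axis. $\square$

## 5. Recognizing matrix factorizations

*Proof of Theorem 1.1.* Choose the basis of $J$ so that $\varphi_i=x_i$ for $1\le i\le n$. We also write $x_i$ for $p_i$. By Nakayama's lemma and flatness,
$$\mathcal J=R[x_1,\dots,x_n]/(F_1,\dots,F_n),$$
where $F_i$ is a homogeneous lift of $f_i$. For each remaining relevant index $a$, write $\kappa_a=\psi_a(x,t)$ with $\psi_a$ homogeneous. Then $L={\rm Spec}\,\mathcal J\subset T^*M$ is cut out by the $F_i$ and the $p_a-\psi_a$.

Consider the $n\times n$ matrix $\alpha_{ij}=\partial F_i/\partial t_j$. Its entry $\alpha_{ij}$ has weight $q_j-q_i$. So $\alpha$ is block triangular, with one constant diagonal block for each value of the weights.

**Step 1. The diagonal blocks are invertible.** Suppose not, and let $q$ be the smallest weight whose block is singular. Define a vector $(c_j)$ as follows.

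- For $q_j>q$, put $c_j=0$.
- For $q_j=q$, take a non-zero vector in the kernel of the singular block.
- For $q_j<q$, solve the equations $\sum_j\alpha_{ij}c_j=0$ with $q_i<q$. This is possible because the blocks of smaller weight are invertible.

Then $c_j\in R[x]$ has weight $q-q_j$, and $\sum_j\alpha_{ij}c_j=0$ for all $i$. Put $\xi_0=\sum c_j\partial_{t_j}$ and
$$\xi=\xi_0+\sum_a\xi_0(\psi_a)\,\partial_{p_a}.$$
This vector field kills all the equations of $L$, so it is tangent to each component of $L_{red}$. So is the vector field $V$ that generates the grading.

By Lemma 2.1 these components are Lagrangian. Hence the symplectic pairing of $V$ and $\xi$,
$$g=\sum_jq_jx_jc_j-\sum_a(1-q_a)\,t_a\,\xi_0(\psi_a),$$
vanishes on $L_{red}$. Thus $g$ is a nilpotent element of $\mathcal J$, homogeneous of weight $q<1$.

Its image in $J$ is $\sum_jq_jx_jc_j(x,0)$. This has a non-zero linear part, whereas all the $f_i$ lie in $(x)^2$. So the image is non-zero, which contradicts Corollary 4.4(1).

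**Step 2. The potential.** Restrict the deformation to $T=\mathbb C[[t_1,\dots,t_n]]$ by setting the other parameters to zero. By Step 1, the equations $F_i=0$ can be solved as $t_i=-g_i(x)$, with $g_i$ of weight $1-q_i$. So $HH^\bullet(\mathfrak A/T)=\mathbb C[[x]]$ and $J=\mathbb C[x]/(g_1,\dots,g_n)$.

By Lemma 2.1, the bracket
$$\{t_i+g_i,\ t_j+g_j\}=\pm(\partial_ig_j-\partial_jg_i)$$
vanishes in $\mathbb C[[x]]$. Hence $g_i=\partial_iW$ for a quasi-homogeneous polynomial $W$ of weight one, and $J={\sf Jac}(W)$. The hypotheses of Proposition 3.3 hold, and Corollary 3.5 gives the equivalence.

Finally, two quasi-homogeneous singularities in the same number of variables with isomorphic Jacobian rings are right equivalent [MY]. This gives the last statement. $\square$

## 6. Categories of dimension less than one

In this section $A$ is as in $(\dagger)$ and $\hat c<1$.

### 6.1. The Frobenius manifold

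By Corollary 4.4(2) and Frobenius duality, the weights of $J$ lie in $[0,\hat c]$. So all classes are relevant, and $M$ is the whole base of the mini-versal deformation.

The coefficients of the characteristic polynomial of ${\sf Eu}$ define a homogeneous map $M\to\mathbb C^{\dim J}$ between spaces of the same dimension, with positive weights. By Theorem 1.3 its fiber over zero is a point. The map is therefore finite and surjective. It follows that $\mathcal J$ is generically semi-simple.

Next we equip $M$ with a Frobenius structure. Choose the Calabi–Yau trace to be homogeneous. It lifts to cyclic homology by degeneration, so $A$ has a cyclic model [KS].

The weights of $HH_\bullet(A)$ lie in $[-\hat c/2,\hat c/2]$, and $u$ has weight one. So each homogeneous class has a unique homogeneous lift to $HC^-_\bullet(A)$. The higher residue pairings of these lifts are constant for weight reasons. The lifts are eigenvectors of $\nabla_{u\frac d{du}}$, which acts by the weight. They thus form a good $\omega$-compatible splitting in the sense of [AT, Definition 3.7].

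By [AT, Theorem 4.2 and §4.2] we obtain a Frobenius manifold with multiplication $\mathcal J$. Its Euler field is linear in flat coordinates, with positive weights $1-q_a$, so its potential is a polynomial.

Hertling proved that a generically semi-simple Frobenius manifold with positive Euler weights is a product of Frobenius manifolds of irreducible finite Coxeter groups [Her, Theorem 5.25]. As $J$ is local, there is only one factor.

If the Coxeter group is not simply laced, then some fiber of $\mathcal J$ has a two-dimensional local factor of type $I_2(m)$ with $m\ge4$ [Her, §5.3; Str]. Near the corresponding point, ${\rm Spec}\,\mathcal J$ is the singular hypersurface $x^2=z^{m-2}$. We now rule this out.

### 6.2. The symmetric square

In Gromov–Witten theory the groups that are not simply laced are excluded in genus one, by the singularities of the $G$-function [Str]. Following Costello's principle [Cos], we use instead the genus zero theory of the symmetric square. Its Hochschild cohomology has the form found by Lehn and Sorger for Hilbert schemes [LS].

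**Proposition 6.1.** *If a fiber of $\mathcal J$ has a two-dimensional local factor, then ${\rm Spec}\,\mathcal J$ is smooth at the corresponding point.*

*Proof.* Tensoring with ${\sf Cl}_1$ does not change $\mathcal J$. So we may assume that the Calabi–Yau structure is even. Let $P=A\otimes A$, let $\sigma$ exchange the two factors, and put $B=P\rtimes\langle\sigma\rangle$. This algebra is proper. It is Calabi–Yau, using the tensor square of the trace extended by zero to the twisted sector.

**Step 1. The ring $HH^\bullet(B)$.** It is the $\sigma$-invariant part of $(J\otimes J)\oplus HH^\bullet(P,P\sigma)$.

Taking Hochschild cohomology in the second tensor factor first gives $HH^\bullet(P,P\sigma)=HH^\bullet(A,A^!)$, where $A^!={\rm Hom}_{A^e}(A,A^e)$. Since $A^!\cong A$, this is a free $J\otimes1$-module on an even homogeneous generator $s$.

By Serre duality for $P$-bimodules, the product $HH^\bullet(P,P\sigma)^{\otimes2}\to J\otimes J$ followed by the trace is a perfect pairing. Hence $a\mapsto(a\otimes1)s^2$ is injective on $J$, and $s$ has weight $\hat c/2$.

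The Hochschild cohomology of a crossed product is twisted commutative, by Gerstenhaber's homotopy. In our case this says that
$$\beta s=s\beta=\sigma(\beta)s\quad(\beta\in J\otimes J),\qquad s^2=\sigma(s)\,s.$$
By the injectivity just proved, $\sigma(s)=s$. So $HH^\bullet(B)={\rm Sym}^2J\oplus Js$, which is even.

The same holds over $R$, by freeness and Nakayama's lemma. The induced deformation of $B$ therefore has Hochschild cohomology ${\rm Sym}^2\mathcal J\oplus\mathcal Js$, with the following properties:

- ${\rm Sym}^2\mathcal J$ acts on $\mathcal Js$ through the multiplication map $\mathcal J\otimes\mathcal J\to\mathcal J$;
- $s^2$ is killed by the kernel of that map;
- $a\mapsto as^2$ is a split injection of $R$-modules;
- the Kodaira–Spencer classes $\kappa_a\otimes1+1\otimes\kappa_a$ generate ${\rm Sym}^2\mathcal J$.

**Step 2. Deforming by $s$.** There are no obstructions. So we may extend the deformation by a parameter $\tau$ of weight $1-\hat c/2$, with Kodaira–Spencer class $s$. We do this equivariantly for the involution $\sigma\mapsto-\sigma$, $\tau\mapsto-\tau$. The result is a free $R[\tau]$-algebra $\mathcal S$ generated by Kodaira–Spencer classes. Its ideal is involutive by Lemma 2.1.

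**Step 3. Localizing.** Let $O$ be the completed local ring of $M$ at the given point, with maximal ideal $\mathfrak n$. The given factor of $\mathcal J\otimes O$ has the form $O[x]/(x^2-\Delta)$. Here $\Delta\in\mathfrak n$, and $\Delta\ne0$ by generic semi-simplicity. We must show that $\Delta\notin\mathfrak n^2$.

Let $\mathcal S'$ be the factor of $\mathcal S\otimes O[[\tau]]$ in which both tensor slots lie in the given factor. It has rank $3+2=5$. Its ideal is again involutive, since involutivity passes to completions and to direct factors.

By Step 1, at $\tau=0$ we have $s^2=c\,(x\otimes1+1\otimes x)$, where $c$ is a unit of $O[x]/(x^2-\Delta)$. In the closed fiber, $s^3$ is a non-zero multiple of $xs$, and $s^4$ is a non-zero multiple of $x\otimes x$. So $s$ generates $\mathcal S'$, and
$$\mathcal S'=O[[\tau]][s]/(G),\qquad p_i=\psi_i(t,\tau,s)\ \text{ in }\mathcal S'.$$
Here $G$ is the characteristic polynomial of $s$. It is odd in $(\tau,s)$, and the $\psi_i$ can be taken even. Expand them in $(\tau,s)$:
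$$G=as+b\tau+\cdots,\qquad\psi_i=\psi_i^0+\alpha_is^2+\beta_is\tau+\gamma_i\tau^2+\cdots.$$

At $\tau=0$, the eigenvalues of $s$ are $0$ and the square roots of $\pm2\sqrt\Delta\;c(\pm\sqrt\Delta)$. So $a$ is a unit times $\Delta$. Also some $\alpha_i$ is a unit, because the $p_i$ generate the even part of the closed fiber $\mathbb C[s]/(s^5)$.

**Step 4.** Involutivity gives $\{p_i-\psi_i,G\}\in(G)$. That is,
$$\partial_{t_i}G=\partial_s\psi_i\,\partial_\tau G-\partial_\tau\psi_i\,\partial_sG+\ell_iG$$
for some $\ell_i$. Let $\ell_i^0$ be the value of $\ell_i$ at $\tau=s=0$. Comparing the terms linear in $(\tau,s)$, we get
$$\partial_{t_i}a=2\alpha_ib+(\ell_i^0-\beta_i)a,\qquad\partial_{t_i}b=(\ell_i^0+\beta_i)b-2\gamma_ia.$$

The non-zero ideal $(a,b)\subset O$ is thus stable under all derivatives, so it is the unit ideal. Since $a\in\mathfrak n$, the element $b$ is a unit. The first equation now shows that some $\partial_{t_i}a$ is a unit. Hence $\Delta\notin\mathfrak n^2$. $\square$

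### 6.3. The classification

*Proof of Theorem 1.2.* Suppose that $\hat c<1$. By Section 6.1 and Proposition 6.1, $M$ is the Frobenius manifold of a Coxeter group of type $A$, $D$ or $E$. This is the Frobenius manifold of the corresponding simple singularity $W_0$ [Her, §5.3]. So $J\cong{\sf Jac}(W_0)$, and the weights agree because both are read off from the Euler field. By Theorem 1.1, $\mathcal C$ is ${\sf MF}(W_0)$ or ${\sf MF}(W_0+z^2)$.

Conversely, suppose that $\mathcal C\simeq{\sf MF}(W)$ with $W$ simple. The weights of $J$ are the numbers $1-w$, where $w$ runs over the eigenvalues of the linear part of the Euler field on the mini-versal base. That field corresponds to the class $[\sum_k\frac{2-k}2\mathfrak m_k(t)]$, so it does not depend on the grading. The weights are therefore those of ${\sf Jac}(W)$, and $\hat c=1-2/h<1$, where $h$ is the Coxeter number. $\square$
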